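\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,amscd,enumerate}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\usepackage[hmargin=30mm,vmargin=35mm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\hw}{\mathrm{hw}}
\newcommand{\cok}{\mathrm{cok}\,J}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\tr}{\mathrm{tr}}
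\newcommand{\pr}{\mathrm{pr}}
\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\im}{im}

\title{Topological Cyclic Homology and the Hatcher--Waldhausen Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hatcher--Waldhausen map, from $G/O$ to the stable space of smooth $h$-cobordisms on a disc, is injective on all homotopy groups. It embeds the space $\cok$ as a retract at every prime, and it admits a retraction after $2$-completion. We also prove that a stable spherical fibration over a finite complex comes from a smooth bundle of compact manifolds if and only if it comes from a vector bundle. The proofs rest on a calculation of the cyclotomic trace on the units of the sphere spectrum. The trace defines a logarithm, which we evaluate on the Burnside rings of finite $p$-groups.
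\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper shows that the whole of $\pi_*(G/O)$ occurs in the stable pseudo-isotopy theory of a disc. Here $G$ is the monoid of stable self-equivalences of spheres and $O$ is the infinite orthogonal group. Our tool is the topological cyclic homology of the sphere spectrum $\Sp$.

Let $\Wh$ be the cofiber of the unit map $\iota\colon\Sp\to K(\Sp)$. By the stable parametrized $h$-cobordism theorem \cite{WJR}, the space $\HH=\Omega^{\infty+1}\Wh$ is the stable space of smooth $h$-cobordisms on a disc, and $\Omega\HH$ is the stable space of smooth pseudo-isotopies. They are retracts of the corresponding spaces for every non-empty compact smooth manifold. A construction of Hatcher turns a vector bundle with a fiber homotopy trivialization of its sphere bundle into a family of $h$-cobordisms. Waldhausen \cite[Section 3]{Wa} placed this construction in a map of fibration sequences
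\begin{equation}\label{wald}
\begin{CD}
G/O @>>> BO @>>> BG\\
@V{\hw}VV @VVV @VV{i}V\\
\HH @>>> \Omega^\infty\Sp @>{\iota}>> \Omega^\infty K(\Sp),
\end{CD}
\end{equation}
where $i$ is the inclusion of $BG=BGL_1(\Sp)$. The map $\hw$ is called the Hatcher--Waldhausen map. It is the basic geometric source of stable pseudo-isotopies, and its fiber also appears in the study of exact Lagrangians \cite{Kr}.

B\"okstedt \cite{Bok} proved that $\hw$ is a rational equivalence. The torsion subgroup of $\pi_*(G/O)$ is the cokernel of the $J$-homomorphism, and much less has been known about its fate. B\"okstedt and Waldhausen \cite{BW} showed that the composite $BSG\to \Omega^\infty K(\Sp)\to\Omega^\infty\Sp$ is multiplication by $\eta$, and used this to detect $\pi_2(G/O)$. Rognes \cite{R02} computed the $2$-primary homotopy groups of $\Wh$ up to extensions through degree $18$ and proved that $\hw$ is $2$-primary injective in a range of low degrees. At odd primes, the calculations of Rognes \cite{R03} and Blumberg--Mandell \cite{BM} exhibit an abstract copy of $\pi_*(\cok)$ in $\pi_{*+1}\Wh$. To our knowledge, injectivity of $\hw$ in all degrees was not known at any prime.

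These calculations start from the description of $\TC(\Sp;p)$ by B\"okstedt--Hsiang--Madsen \cite{BHM}. H\o genhaven \cite{Ho} refined that description to the real setting, with the aim of understanding the involution on stable pseudo-isotopy spaces. A central part of it is a map from $\TC(\Sp;p)$ to the $p$-completion of $\Sigma\Sigma^\infty_+B\T$, where $\T$ is the circle group. We determine what this map does to the geometric classes in \eqref{wald}.

The paper is organized as follows. In Section 1 we show that the $\T$-equivariant trace of a unit is its circle transfer in the cohomology theory $gl_1\Sp$. This is an equivariant form of the theorem of \cite{BW} and of its generalization by Schlichtkrull \cite{Sch}. We then use $\TC(\Sp;p)$ to define a loop map $\ell\colon SG\to\Omega^\infty\Sp_p$ which factors through $\hw$.

In Section 2 we compute $\ell$ on the Burnside ring of a finite $p$-group. The formula resembles the logarithms of Oliver--Taylor \cite{Ol}, tom Dieck \cite{tD} and Rezk \cite{Re}. For elementary abelian groups it shows that $\ell$ hits the regular representation, up to smaller orbits, as soon as the rank is at least two.

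In Section 3 we deduce that $\ell$ restricts to a self-equivalence of $\cok$. The argument is homological, in the manner of the Kahn--Priddy theorem \cite{KP}.

Section 4 treats the $K(1)$-local part of the problem and proves the three theorems that we now state. Appendix A records the classical facts about $G/O$ that we use.

\begin{bigthm}\label{A}
The map $\hw_*\colon\pi_n(G/O)\to\pi_n\HH=\pi_{n+1}\Wh$ is injective for all $n$.
\end{bigthm}

After completion at a prime, $G/O$ is the product of $BSO$ and $\cok$.

\begin{bigthm}\label{B}
For every prime $p$, the composite $\cok\to G/O\xrightarrow{\hw}\HH$ admits a retraction after $p$-completion. After $2$-completion, the map $\hw\colon G/O\to\HH$ itself admits a retraction.
\end{bigthm}

Dwyer--Weiss--Williams \cite{DWW} showed that algebraic $K$-theory obstructs the existence of a smooth compact fiber structure on a fibration; see also \cite{KW}. For spherical fibrations we identify the obstruction with the classical obstruction to linearity.

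\begin{bigthm}\label{C}
Let $\xi\colon Y\to BG$ be a stable spherical fibration over a finite complex. The following are equivalent.
\begin{enumerate}[(i)]
\item The map $\xi$ lifts to $BO$.
\item Some smooth bundle of compact manifolds over $Y$, possibly with boundary, is a spherical fibration in the stable class $\xi$.
\item The composite $Y\to BG\to\Omega^\infty K(\Sp)\to\Omega^\infty\Wh$ is null-homotopic.
\end{enumerate}
\end{bigthm}

The second part of Theorem \ref{B} and the $2$-primary part of Theorem \ref{C} use a map constructed by Rognes \cite{R02} to handle the factor $BSO$. We do not decide whether that factor splits off $\HH$ at odd primes. We determine the duality involution only on the torsion classes of Theorem \ref{A}; see Remark \ref{involution}.

\medskip
Throughout, $p$ is a prime and $N$ is a power of $p$. We write $C_N\subset\T$ for the subgroup of order $N$, and $\Sp_p$, $KO_p$, $KU_p$ for $p$-completions. For a spectrum $E$ and a space $Y$, the groups $E^*(Y)$ are unreduced. Singular homology and cohomology have coefficients in $\mathbb F_p$. Connective spectra underlying infinite loop spaces are written in lower case, as in $sg$, $g/o$ and $bso$.

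\section{Topological cyclic homology of the sphere spectrum}

\subsection{Transfers}
The map $\pi_N\colon BC_N=E\T/C_N\to B\T$ is a principal $\T/C_N$-bundle. The invariant framing of the circle gives transfers
\[
\pi_{N!}\colon E^k(Y\times BC_N)\to E^{k-1}(Y\times B\T),
\]
natural in $E$ and $Y$. The transfer $\pi_{1!}$ is induced by a stable map $\tau\colon\Sigma\Sigma^\infty_+B\T\to\Sp$, whose restriction to the bottom cell is $\eta$. Comparing a transfer with a norm map or a suspension isomorphism introduces universal signs. They affect only the sign of the map $\ell$ below, and we suppress them.

Let $\tr_N\colon E^k(Y)\to E^k(Y\times BC_N)$ be the transfer of the covering $E\T\to BC_N$. Let $\psi$ denote the maps $B\T\to B\T$ and $BC_N\to BC_{N/p}$ induced by $z\mapsto z^p$. Let $a$ be the action map of $\T/C_N$ on $Y\times BC_N$. We define an operator $d$ of degree $-1$ on $E^*(Y\times BC_N)$ by
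\[
a^*x=x+\theta\cdot dx,
\]
where $\theta$ generates $\Sp^1(\T/C_N)$.

For an $E_\infty$-ring $R$ we have $(gl_1R)^0(Y)=R^0(Y)^\times$. Translation of loops gives a natural isomorphism $(gl_1R)^{-1}(Y)\cong R^{-1}(Y)$, which we treat as an identification.

\begin{lemma}\label{transfers}
The following hold.
\begin{enumerate}[(i)]
\item $\pi_{1!}=\pi_{N!}\circ\tr_N$, and $\psi^*\circ\pi_{N/p\,!}=\pi_{N!}\circ\psi^*$ for $N\ge p$.
\item $2\,\pi_N^*\circ\pi_{N!}=2d$.
\item In $R$-cohomology, $d$ is a derivation. In $gl_1R$-cohomology, $d$ takes a unit $v$ to $v^{-1}dv$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first formula in (i) is transitivity of transfers. The second is base change, since $\psi$ induces an isomorphism $\T/C_N\to\T/C_{N/p}$ on fibers. Base change also identifies $\pi_N^*\pi_{N!}x$ with the transfer of $a^*x$ along the projection away from the circle. That transfer takes $1$ to $\eta$ and $\theta$ to $1$, so $\pi_N^*\pi_{N!}=d+\eta$. This gives (ii). Finally, $a^*$ is a ring map, $\theta^2=0$, and $a^*v=v(1+\theta v^{-1}dv)$. This gives (iii).
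\end{proof}

\subsection{The projection to $B\T$}
Let $\BB$ be the $p$-completion of $\Sigma^\infty_+B\T$, and let $\varepsilon\colon\BB\to\Sp_p$ collapse $B\T$ to a point. The norm map
\[
\Nm\colon\Sigma\BB\to\Sp_p^{h\T}=\Map(B\T,\Sp_p)
\]
is adjoint to the transfer of $1$ along the diagonal $B\T\to B\T\times B\T$, regarded as a circle bundle. We write $\TC(\Sp;p)$ for $p$-complete topological cyclic homology, and $\pr\colon\TC(\Sp;p)\to\Sp_p^{h\T}$ for the canonical map.

\begin{prop}[\cite{BHM}, {\cite[Section IV.3]{NS}}]\label{lambda}
There is a map $\lambda\colon\TC(\Sp;p)\to\Sigma\BB$ such that $\Nm\circ\lambda=(1-\psi^*)\circ\pr$. The map $\Nm$ admits a retraction.
\end{prop}

\begin{proof}
The spectrum $\TC(\Sp;p)$ is the fiber of $\can-\varphi\colon\Sp_p^{h\T}\to(\Sp^{tC_p})^{h\T}$, and $\Nm$ is the fiber of $\can$. The Frobenius of the sphere is the composite $\Sp\to\Sp^{hC_p}\to\Sp^{tC_p}$, so $\varphi=\can\circ\psi^*$. Hence $\can\circ(1-\psi^*)\circ\pr$ is null, which provides $\lambda$. By the Segal conjecture for $C_p$, the map $\varphi$ is an equivalence. Thus $\can$ has a section and $\Nm$ has a retraction.
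\end{proof}

This is the map underlying the projection in \cite[Theorem B]{Ho} for the trivial group.

\subsection{The trace of a unit}
For an $E_\infty$-ring $R$ there is a $\T$-equivariant augmentation $\THH(R)\to R$. We consider the composite
\[
t\colon BGL_1(R)\to\Omega^\infty K(R)\to\Omega^\infty\THH(R)^{h\T}\to\Map(B\T,\Omega^\infty R).
\]

\begin{prop}\label{trace}
The map $t$ lands in $\Map(B\T,GL_1R)$, and it is the map which represents the transfer
\[
\pi_{1!}\colon(gl_1R)^1(Y)\to(gl_1R)^0(Y\times B\T).
\]
\end{prop}

\begin{proof}
Put $\gamma=gl_1R$ and $\Gamma=\Omega^\infty\gamma$. The map $B\Gamma\to\Omega^\infty K(R)$ factors through the $K$-theory of the spherical group ring $\Sp[\Gamma]$. We have $\THH(\Sp[\Gamma])=\Sigma^\infty_+LB\Gamma$, and the trace of $B\Gamma\to\Omega^\infty K(\Sp[\Gamma])$ is induced by the inclusion of constant loops $B\Gamma\to(LB\Gamma)^{h\T}$; see \cite{BHM}.

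For $E_\infty$-rings, $\THH$ is the tensor with $\T$. Hence $LB\Gamma=\Omega^\infty(\T_+\wedge\gamma)$, and the map $\THH(\Sp[\Gamma])\to R$ is induced by the collapse $\T_+\wedge\gamma\to\gamma$. The inclusion of constant loops is an equivalence
\[
\Omega^\infty\Sigma\gamma\to\Omega^\infty(\T_+\wedge\gamma)^{h\T}.
\]
It is natural in the connective spectrum $\gamma$, and both sides preserve products, so it is a natural map of spectra. The norm is another natural equivalence $\Sigma\gamma\to(\T_+\wedge\gamma)^{h\T}$. The identity functor of connective spectra has only the automorphisms $\pm1$, so the two agree up to sign. By naturality of the norm, $t$ is therefore the infinite loop map of
\[
\Sigma\gamma\to\Sigma\gamma_{h\T}\to\gamma^{h\T},
\]
with $\T$ acting trivially on $\gamma$. This composite is induced by $\tau$.
\end{proof}

Restricting to the base point of $B\T$ recovers the multiplication by $\eta$ of \cite{BW,Sch}.

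\begin{definition}
We identify $\TC(\Sp_p;p)$ with $\TC(\Sp;p)$. Let $y\colon GL_1(\Sp_p)\to\Omega^\infty\BB$ be the loop map of
\[
BGL_1(\Sp_p)\to\Omega^\infty K(\Sp_p)\to\Omega^\infty\TC(\Sp;p)\xrightarrow{\lambda}\Omega^\infty\Sigma\BB .
\]
Let $\Lambda\colon BGL_1(\Sp_p)\to\Omega^\infty\Sigma\Sp_p$ be the composite of this map with $\varepsilon$. The \emph{logarithm} is $\ell=\Omega\Lambda=\varepsilon\circ y$.
\end{definition}

Since $\pi_0\Sigma\BB=0$, the map $K(\Sp)\to\Sigma\BB$ factors through $\Wh$. So the restriction of $\Lambda$ to $BG$ factors through $\Omega^\infty\Wh$. By \eqref{wald}, the restriction of $\ell$ to $SG$ factors as
\begin{equation}\label{factor}
SG\to G/O\xrightarrow{\hw}\HH\to\Omega^\infty\Sp_p.
\end{equation}
In particular, $\ell$ is null on $SO$. Propositions \ref{lambda} and \ref{trace} give, for $u\in\Sp_p^0(Y)^\times$,
\begin{equation}\label{key}
\Nm(y(u))=(1-\psi^*)\,\pi_{1!}(u)\in\Sp_p^{-1}(Y\times B\T),
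\end{equation}
where the transfer is formed in $gl_1\Sp_p$-cohomology.

\section{The logarithm on Burnside rings}

Let $P$ be a finite $p$-group, and let $A(P)$ be its Burnside ring tensored with $\Z_p$. The Segal conjecture \cite{Ca} identifies $A(P)$ with $\Sp_p^0(BP)$. The marks $\phi_H[X]=|X^H|$, for $H\le P$, embed $A(P)$ in a product of copies of $\Z_p$, with cokernel annihilated by $|P|$. If $|X|\equiv1$ mod $p$, then all marks of $X$ are $\equiv1$ mod $p$, and $[X]$ is a unit. For a character $\alpha\colon H\to\T$ we write $|\alpha|$ for its order.

\begin{theorem}\label{formula}
Let $X$ be a finite $P$-set with $|X|\equiv1$ mod $p$. For every $H\le P$,
\[
\phi_H(\ell[X])=\sum_{\alpha\colon H\to\T}\left(\frac{\log|X^{\ker\alpha}|}{|\alpha|}-\frac{\log|X^{\ker\alpha^p}|}{p\,|\alpha^p|}\right),
\]
where $\log$ is the $p$-adic logarithm.
\end{theorem}

Before the proof we treat the additive transfer. Let $\mathcal I_N\subset A(P\times C_N)$ be the ideal spanned by the sets on which $C_N$ acts freely. It has a basis of orbits $(P\times C_N)/\Gamma_\alpha$, where $\Gamma_\alpha$ is the graph of a homomorphism $\alpha\colon H\to C_N$ with $H\le P$. Passing to $C_N$-orbits defines a linear map $\mathcal I_N\to A(P)$, $z\mapsto z/C_N$. In a $C_N$-free set, each point over an $H$-fixed orbit is fixed by exactly one graph $\Gamma_\alpha$ with domain $H$. Therefore
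\begin{equation}\label{orbits}
\phi_H(z/C_N)=\frac1N\sum_{\alpha\colon H\to C_N}\phi_{\Gamma_\alpha}(z).
\end{equation}

\begin{lemma}\label{free}
For $z\in\mathcal I_N$ there is a class $y_z\in\BB^0(BP)$ such that $\varepsilon(y_z)=z/C_N$ and $\Nm(y_z)=\pi_{N!}(z)$, where the transfer is formed in $\Sp_p$-cohomology.
\end{lemma}

\begin{proof}
By linearity we may take $z=[(P\times C_N)/\Gamma_\alpha]$. Then $\pi_{N!}(z)$ is the transfer of $1$ along the composite
\[
BH\to BH\times B\T\to BP\times B\T .
\]
The first map is the graph of $B\alpha$, which is the pullback of the diagonal of $B\T$ along $B\alpha\times\mathrm{id}$. So we may let $y_z$ be the transfer from $H$ to $P$ of the class of $B\alpha$ in $\BB^0(BH)$. Its image under $\varepsilon$ is $[P/H]=z/C_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
Let $N\ge p|P|^2$, and let $X^N$ be the $P\times C_N$-set of maps $C_N\to X$. The transfer $\tr_N$ in $gl_1\Sp_p$-cohomology is the $C_N$-power operation. The map from finite sets to $\Omega^\infty\Sp$ is a multiplicative $E_\infty$-map, so $\tr_N[X]=[X^N]$. Put
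\[
v_N=[X^N]/\psi^*[X^{N/p}],\qquad z_N=v_N-1 .
\]
The set $\psi^*X^{N/p}$ is the set of $C_p$-fixed points in $X^N$, and $C_N$ acts freely on its complement. Hence $z_N\in\mathcal I_N$. The points of $X^N$ fixed by $\Gamma_\alpha$ are the $H$-equivariant maps $C_N\to X$, so
\begin{equation}\label{marks}
\phi_{\Gamma_\alpha}(z_N)=|X^{\ker\alpha}|^{N/|\alpha|}\cdot|X^{\ker\alpha^p}|^{-N/(p|\alpha^p|)}-1 .
\end{equation}
By \eqref{orbits}, the marks of $z_N/C_N$ converge, as $N\to\infty$, to the numbers in the statement. Since $A(P)$ is torsion free, it suffices to show that
\[
\delta_N=2\big(y[X]-y_{z_N}\big)
\]
tends to zero in $\BB^0(BP)$. The theorem then follows by applying $\varepsilon$.

We first show that $z_N^2$ is divisible by $N/|P|^2$. Both exponents in \eqref{marks} are multiples of $N/(p|P|)$, so these marks are divisible by $N/|P|$. Every subgroup of a graph is a graph. Hence the restriction of $z_N$ to $A(\Gamma_\alpha)$ is divisible by $N/|P|^2$. By Frobenius reciprocity, so is the product of $z_N$ with any basis element of $\mathcal I_N$, and hence so is $z_N^2$.

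Next, \eqref{key} and Lemma \ref{transfers}(i) give
\[
\Nm(y[X])=\pi_{N!}[X^N]-\pi_{N!}\psi^*[X^{N/p}]=\pi_{N!}(v_N),
\]
with transfers in $gl_1\Sp_p$-cohomology. We restrict to $BP\times BC_N$ and use Lemma \ref{transfers}(ii),(iii) and Lemma \ref{free}. Since $v_N^{-1}-1=-z_N+z_N^2v_N^{-1}$, we obtain
\[
\pi_N^*\Nm(\delta_N)=2(v_N^{-1}-1)\,dz_N=-d(z_N^2)+2z_N^2v_N^{-1}dz_N .
\]
This class is divisible by $N/|P|^2$. So is its restriction $\pi_{N_0}^*\Nm(\delta_N)$, for every $N_0\le N$.

Finally, consider the homomorphism
\[
(\pi_{N_0}^*\circ\Nm)_{N_0}\colon\BB^0(BP)\to\prod_{N_0}\Sp_p^{-1}(BP\times BC_{N_0}).
\]
All groups here are pro-$p$ groups, being limits of the corresponding finite groups for finite skeleta and finite coefficients, and the homomorphism is continuous. It is injective, because $\Nm$ has a retraction and $\operatorname{colim}BC_{N_0}\to B\T$ is a mod $p$ homology isomorphism; there is no $\lim^1$-term by compactness. It is therefore a homeomorphism onto its image. We have shown that the image of $\delta_N$ tends to zero, so $\delta_N$ tends to zero.
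\end{proof}

Let $V_k=C_p^k$. For an elementary abelian group $V$ put $\reg_V=[V]-|V|\in A(V)$. We use the same name for the pullback of this element along a surjection onto $V$. Define
\[
X_k=\begin{cases}*\sqcup V_1\sqcup V_1&\text{if $p=2$ and $k=1$,}\\ *\sqcup V_k&\text{otherwise,}\end{cases}
\qquad u_k=[X_k]/|X_k|\in A(V_k)^\times .
\]
The element $u_k$ has augmentation $1$, so it is a map from $BV_k$ to the $p$-completion of $SG$.

\begin{corollary}\label{elementary}
We have $\ell(u_1)=0$. For $k\ge2$ there are $a_k,b_k\in\Z_p^\times$ such that
\[
\ell(u_k)=a_k\,\reg_{V_k}+b_k\sum_W\reg_{V_k/W},
\]
where $W$ runs through the subgroups of order $p$.
\end{corollary}

\begin{proof}
Since $\ell$ is a loop map, $\ell(u_k)$ is obtained from $\ell[X_k]$ by subtracting its augmentation. By Theorem \ref{formula}, the mark of $\ell[X_k]$ is $(1-\frac1p)\log|X_k|$ at subgroups of rank $0$ and $1$. It is zero at subgroups of higher rank, since there every character has non-trivial kernel. This proves the claim for $k=1$. For $k\ge2$, comparison of marks gives
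\[
\ell[X_k]=b_k\Big(\sum_W[V_k/W]-(1+p+\dots+p^{k-2})[V_k]\Big),\qquad b_k=\frac{(p-1)\log(1+p^k)}{p^k}.
\]
Both $b_k$ and $1+p+\dots+p^{k-2}$ are units.
\end{proof}

\section{The cokernel of $J$}

In this section all spaces are $p$-completed, and $Q$ is the zero component of $\Omega^\infty\Sp_p$. We compare $\ell\colon SG\to Q$ with the classical infinite loop map $\Log\colon SG\to BSO$ recalled in Appendix A. Both maps are null on $SO$.

We write $\Pi(-)$ for Poincar\'e series and compare such series coefficientwise. Put
\[
\Pi_A=\begin{cases}\prod_{i\ge1}(1+t^i)&\text{if $p=2$,}\\ \prod_{i\ge1}(1+t^{2i(p-1)-1})&\text{if $p$ is odd,}\end{cases}
\qquad \Pi_B=\prod_{i\ge1}(1-t^{2i(p-1)})^{-1}.
\]
Then $\Pi_A\Pi_B$ is the Poincar\'e series of the free graded commutative algebra on $\widetilde H_*(B\Sigma_p)$, which for $p=2$ means the polynomial algebra.

\begin{lemma}\label{upper}
We have $\Pi(H_*Q)\le\Pi_A\,\Pi_B\,\Pi(\im\ell_*)$.
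\end{lemma}

\begin{proof}
By the Barratt--Priddy--Quillen theorem, $H_*Q=H_*B\Sigma_\infty$. The homology of a symmetric group is spanned by the images of the homology of its elementary abelian $p$-subgroups \cite{Q71}. A permutation representation of such a subgroup is a sum of regular representations of quotients. Hence the algebra $H_*Q$ is generated by the images of the maps $\reg_{V_k}\colon BV_k\to Q$, for $k\ge1$.

Sending a map $BV_k\to Q$ to the induced map from $\widetilde H_*BV_k$ to the indecomposables of $H_*Q$ is additive, and hence $\Z_p$-linear. By Corollary \ref{elementary} and induction on $k$, the algebra $H_*Q$ is therefore generated by the subalgebra $\im\ell_*$ together with the image of $\reg_{V_1}$. The latter map factors through $B\Sigma_p$.
\end{proof}

Let $\mathcal A$ be the image of $H_*SO\to H_*SG$. Let $\mathcal B\subset H_*BSO$ be the subalgebra generated by the image of $\Log(u_1)\colon BV_1\to BSO$.

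\begin{lemma}\label{lower}
We have $\Pi(\mathcal A)\ge\Pi_A$ and $\Pi(\mathcal B)\ge\Pi_B$.
\end{lemma}

\begin{proof}
Suppose $p=2$. The suspensions of the Stiefel--Whitney classes generate $H^*SO$ and are defined on $SG$. So $H_*SO\to H_*SG$ is injective, and $\Pi(H_*SO)=\Pi_A$. Suppose $p$ is odd. The Wu class $q_i\in H^{2i(p-1)}BSG$ restricts in $H^*BSO$ to $\pm\frac{p-1}2$ times a Pontryagin class, modulo decomposables. So the image of $H^*SG\to H^*SO$ contains an exterior algebra on generators of degrees $2i(p-1)-1$. This proves the first inequality.

The character of $u_1$ is $1$ at the identity and $1/|X_1|$ elsewhere. By \eqref{rezk}, the complexification of $\Log(u_1)$ is
\[
\frac{\log|X_1|}{p}\sum_{j=1}^{p-1}(L^j-1),
\]
where $L$ is a faithful character of $V_1$.

For odd $p$ the coefficient is a unit. Write $H_*BU=\mathbb F_p[\beta_1,\beta_2,\dots]$. A generator of $H_{2n}BV_1$ maps to a unit multiple of $\sum_jj^n\beta_n$ modulo decomposables, and this is non-zero when $p-1$ divides $n$. The bound follows.

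For $p=2$, complexification is an isomorphism on $KO_2^0(BV_1)$, and $\frac12\log5$ is twice a unit $\nu$. The map $\nu(L-1)\colon BV_1\to BO$ takes the generators of $H_nBV_1$ to polynomial generators $x_n$ of $H_*BO$. Its double takes the generator of $H_{2n}BV_1$ to $\sum_jx_jx_{2n-j}=x_n^2$. So the image of $\mathcal B$ in $H_*BO$ contains $\mathbb F_2[x_1^2,x_2^2,\dots]$.
\end{proof}

\begin{prop}\label{kernel}
The Hopf algebra kernel of $(\ell,\Log)_*\colon H_*SG\to H_*(Q\times BSO)$ is $\mathcal A$.
\end{prop}

\begin{proof}
Let $\mathcal K$ be the kernel and $\mathcal J$ the image. Then $\mathcal A\subset\mathcal K$. For a surjection of connected bicommutative Hopf algebras of finite type, the Poincar\'e series of the source is the product of those of the kernel and the target \cite{MiMo}. Since $\ell(u_1)=0$, the kernel of the surjection $\mathcal J\to\im\ell_*$ contains $1\otimes\mathcal B$. The spaces $Q$ and $SG$ are homotopy equivalent, so Lemmas \ref{lower} and \ref{upper} give
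\[
\Pi(H_*Q)=\Pi(\mathcal K)\,\Pi(\mathcal J)\ge\Pi(\mathcal A)\,\Pi(\mathcal B)\,\Pi(\im\ell_*)\ge\Pi(H_*Q).
\]
Equality holds throughout, which forces $\Pi(\mathcal K)=\Pi(\mathcal A)$.
\end{proof}

The additive and multiplicative forms $\cok=\Omega^\infty c$ and $\cok_\otimes=\Omega^\infty c_\otimes$ are defined in Appendix A.

\begin{theorem}\label{cokj}
The restriction of $\Lambda$ to $B\cok_\otimes$ lifts to an equivalence
\[
\Lambda'\colon B\cok_\otimes\to\Omega^\infty\Sigma c .
\]
\end{theorem}

\begin{proof}
The space $B\cok_\otimes$ is $K(1)$-acyclic by Theorem \ref{classical}, and it is $2$-connected. So the composite of $\Lambda$ with $\Sp_p\to L_{K(1)}\Sp$ is null on it, and a lift $\Lambda'$ exists. Put $\ell'=\Omega\Lambda'\colon\cok_\otimes\to\cok$.

Let $x\in H_*\cok_\otimes$ be a primitive element with $\ell'_*x=0$. Its image in $H_*SG$ is primitive and is annihilated by $\ell_*$. It is also annihilated by $\Log_*$, since $\Log$ is null on $\cok_\otimes$. By Proposition \ref{kernel}, this image comes from $\widetilde H_*SO$, so it vanishes in $H_*(G/O)$. But $\cok_\otimes\to G/O$ has a retraction, and so $x=0$.

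A map of connected coalgebras which is injective on primitives is injective. The source and target of $\ell'$ are homotopy equivalent, simply connected and of finite type. Hence $\ell'$ is a homology isomorphism, and so an equivalence. It follows that $\Lambda'$ is an equivalence.
\end{proof}

\begin{corollary}\label{retract}
The composite $\cok_\otimes\to G/O\xrightarrow{\hw}\HH$ has a retraction.
\end{corollary}

\begin{proof}
Compose the map $\HH\to Q$ of \eqref{factor} with a retraction $Q\to\cok$, which exists by Corollary \ref{inj}. The resulting map $\cok_\otimes\to\cok$ is the equivalence $\ell'$.
\end{proof}

\section{The Hatcher--Waldhausen map}

\subsection{Homotopy groups}

\begin{proof}[Proof of Theorem \ref{A}]
The group $\pi_n(G/O)$ is finitely generated, and it vanishes for $n\le1$. By \cite{Bok}, the kernel of $\hw_*$ is finite. Let $z$ be an element of the kernel of $p$-power order. The $J$-homomorphism is injective on the torsion of $\pi_{n-1}O$ \cite{Ad}. So $z$ is the image of some $x\in\pi_nSG=\pi_n\Sp$, and $i_*x=\iota(x')$ for some $x'\in\pi_{n+1}\Sp$. Applying the trace to $\THH(\Sp)=\Sp$ and using Proposition \ref{trace}, we get $x'=\eta x$. The map $BG\to\Omega^\infty K(\Z)$ factors through $BGL_1(\Z)$. Hence $\eta x$ maps to zero in $K_{n+1}(\Z)$.

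We claim that the map $e$ of Theorem \ref{classical} annihilates $z$. The class $e(z)$ is the image of $x$ in $\pi_nKO_p$. If it is non-zero, then $p=2$ and $n\equiv1$ or $2$ mod $8$. In the first case $\eta x$ has non-zero image in $\pi_{n+1}KO$. In the second case $\eta x$ has real $e$-invariant $\frac12$ by \cite[Section 12]{Ad}. Both invariants factor through $K_{n+1}(\Z)$ by \cite{Q76}, so either case gives a contradiction.

Thus $z$ lies in $\pi_n\cok_\otimes$, and $z=0$ by Corollary \ref{retract}.
\end{proof}

\begin{remark}\label{involution}
Spanier--Whitehead duality defines an involution on $K(\Sp)$ which fixes the unit, and hence an involution on $\Wh$. It restricts to inversion on $BG$. So it acts by $-1$ on the subgroup $\pi_n\Sp/\im J$ of $\pi_{n+1}\Wh$ provided by Theorem \ref{A}. This agrees with the suspension by the sign representation in \cite[Theorem C]{Ho}.
\end{remark}

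\subsection{The prime two}
In this subsection $p=2$, and all spaces and spectra are $2$-completed. We use the following result, of which we need only that $M$ is an isomorphism on $\pi_3$.

\begin{theorem}[Rognes \cite{R02}]\label{rognes}
There are a spectrum $g/o_\oplus$, whose underlying space is homotopy equivalent to $G/O$, and a $9$-connected map of spectra $M\colon\Wh\to\Sigma g/o_\oplus$.
\end{theorem}

\begin{lemma}\label{atomic}
Let $f$ be a self-map of $BSO$. If $f$ is non-zero on $\pi_2$, then it is an equivalence. Otherwise it is nilpotent on each mod $2$ homotopy group.
\end{lemma}

\begin{proof}
Modulo decomposables we have $f^*w_n\equiv\epsilon_nw_n$ with $\epsilon_n\in\mathbb F_2$. The Wu formula gives
\[
\mathrm{Sq}^1w_{2b}\equiv w_{2b+1}\equiv\mathrm{Sq}^bw_{b+1}\qquad(b\ge1).
\]
Hence all $\epsilon_n$ are equal to $\epsilon_2$. If $\epsilon_2=1$, then $f^*$ is surjective, and so bijective. If $\epsilon_2=0$, then $f^*$ is nilpotent in each degree. The mapping telescope of $f$ is then simply connected with trivial mod $2$ homology, so its mod $2$ homotopy groups vanish.
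\end{proof}

Let $\Phi$ be the Bousfield--Kuhn functor; see Appendix A. We have $\Phi(\cok)=L_{K(1)}c=0$, so $\Phi(e)$ is an equivalence and
\[
L_{K(1)}g/o_\oplus\simeq\Phi(G/O)\simeq KO_2 .
\]
Since $\Wh$ is $2$-connected, the composite of $M$ with the localization map lifts to a map $\rho\colon\Wh\to\Sigma bso$. Let $\bar\rho\colon\HH\to BSO$ and $m\colon\HH\to G/O$ be the maps of spaces induced by $\rho$ and $M$. Let $s\colon BSO_\otimes\to G/O$ be a section of $e$.

\begin{prop}\label{bso}
The composite $\bar\rho\circ\hw\circ s$ is an equivalence.
\end{prop}

\begin{proof}
We identify the spaces $BSO_\otimes$ and $BSO$. The self-map $e\circ m\circ\hw\circ s$ is non-zero on $\pi_2$ by Theorems \ref{A} and \ref{rognes}. By Lemma \ref{atomic} it is an equivalence. So $\Phi(m\circ\hw\circ s)$ is an equivalence, and hence so is $\Phi(\bar\rho\circ\hw\circ s)$. The $v_1$-periodic homotopy groups of $BSO$ are non-zero. Therefore $\bar\rho\circ\hw\circ s$ is not nilpotent on all mod $2$ homotopy groups, and Lemma \ref{atomic} shows that it is an equivalence.
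\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The first statement is Corollary \ref{retract}. For the second, pair $\bar\rho$ with the retraction of that corollary to get a map $\HH\to BSO\times\cok_\otimes$, and precompose with $\hw$. Every map $\cok_\otimes\to BSO$ is null, since the source is simply connected and $K(1)$-acyclic. So on
\[
\pi_*(G/O)=s_*\pi_*BSO_\otimes\oplus\pi_*\cok_\otimes
\]
the composite is triangular, with isomorphisms on the diagonal. It is therefore an equivalence.
\end{proof}

Let $\sigma\colon BSO\times B\cok_\otimes\to BSG$ be the sum of the two natural maps. Let $\rho'$ be the composite of $BSG\to\Omega^\infty\Wh$ with $\Omega^\infty\rho$.

\begin{prop}\label{two}
There is a fibration sequence
\[
BSO\times B\cok_\otimes\xrightarrow{\sigma}BSG\xrightarrow{\rho'}BBSO .
\]
\end{prop}

\begin{proof}
Diagram \eqref{wald} provides a null-homotopy of $\rho'$ on $BSO$. The cofiber of $BSO\to BSO\times B\cok_\otimes$ is $2$-connected and $K(1)$-acyclic, so every map from it to $BBSO$ is null. Hence the null-homotopy extends to one of $\rho'\sigma$.

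By Theorem \ref{classical}, the fiber of $\sigma$ is $BSO_\otimes$, and the natural map to it from the fiber $G/O$ of $BSO\to BSG$ is $e$. The null-homotopy induces a map $f\colon BSO_\otimes\to\Omega BBSO=BSO$ with $f\circ e\simeq\bar\rho\circ\hw$. Then $f\simeq\bar\rho\circ\hw\circ s$, which is an equivalence by Proposition \ref{bso}. The five lemma completes the proof.
\end{proof}

\subsection{Odd primes}
At odd primes the $K(1)$-local part is detected by the circle transfer.

\begin{lemma}\label{measure}
Let $p$ be odd and let $Y$ be a finite complex. If $x\in(L_{K(1)}\Sp)^1(Y)$ satisfies $\pi_{1!}(x)=0$, then its image $\bar x$ in $D=KU_p^1(Y)$ is zero.
\end{lemma}

\begin{proof}
The hypothesis says that $x$ extends over $Y_+\wedge C\tau$. The cofiber $C\tau$ is the Thom spectrum of $\mathbb C-L$ over $B\T$, where $L$ is the tautological line bundle. Let $U$ be its Thom class and put $U'=(L-1)U$. For $r=1+p$, the Adams operation $\psi^r$ satisfies
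\[
\psi^rU=\frac{r(L-1)}{L^r-1}\,U=U+\kappa U',\qquad\psi^rU'=rU',\qquad\kappa=\frac r{L^r-1}-\frac1{L-1}\in\Z_p[[L-1]].
\]
The image of the extension in $KU_p$-cohomology has the form $\bar xU+\mu U'$ with $\mu\in D[[L-1]]$, and it is fixed by all Adams operations. Thus $\bar x$ is fixed, and
\begin{equation}\label{cocycle}
\bar x\kappa=\mu-r\psi^r\mu,
\end{equation}
where $\psi^r(vL^a)=\psi^r(v)L^{ra}$ for $v\in D$.

We regard $D[[L-1]]$ as the module of $D$-valued measures on $\Z_p$, with $L^a$ the Dirac measure at $a$. The group $\Z_p^\times$ acts continuously on the finitely generated $\Z_p$-module $D$. So there is a continuous linear map $I\colon D[[L-1]]\to D$ given by
\[
I(vL^a)=\begin{cases}a^{-1}\psi^{1/a}(v)&\text{if $a\in1+p\Z_p$,}\\0&\text{otherwise.}\end{cases}
\]
It satisfies $I(r\psi^r\mu)=I(\mu)$. Applying $I$ to \eqref{cocycle} gives
\[
\bar x\cdot\int_{1+p\Z_p}a^{-1}d\kappa(a)=0 .
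\]
The integral is congruent mod $p$ to the coefficient of $L$ in the reduction of $\kappa$ modulo $L^p-1$. We have $\kappa(1)=-p/2$, and $\kappa(\zeta)=p/(\zeta-1)$ for a primitive $p$th root of unity $\zeta$. So this reduction is $\sum_{j=0}^{p-1}(j-p/2)L^j$. The integral is therefore a unit, and $\bar x=0$.
\end{proof}

\subsection{Spherical fibrations}

\begin{proof}[Proof of Theorem \ref{C}]
A linear sphere bundle is a smooth bundle of compact manifolds, so (i) implies (ii).

Write $[\xi]\in K(\Sp)^0(Y)$ for the class of $i\circ\xi$. Condition (iii) says that $[\xi]$ lies in the image of $\iota\colon\Sp^0(Y)\to K(\Sp)^0(Y)$. For a smooth bundle $E\to Y$ with compact fibers, the class in $K(\Sp)^0(Y)$ of the family of spectra $\Sigma^\infty_+E_y$ lies in this image, by the smooth index theorem \cite[Theorem 8.5]{DWW}. If $E$ represents $\xi$, then this class is $1\pm[\xi]$ by additivity. So (ii) implies (iii).

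It remains to show that (iii) implies (i). The group $[Y,BG]$ is finite, the map $\xi\mapsto[\xi]$ is multiplicative, and $\iota$ is a ring map. So the classes satisfying (iii) form a subgroup $\mathcal S$. By \eqref{wald}, it contains the image $J(Y)$ of $[Y,BO]$. After adding a line bundle we may assume that $\xi\in\mathcal S$ is oriented. We may also assume that its order is a power of a prime $p$, and we complete at $p$. The image of $[Y,BSO^\wedge_p]$ in $[Y,BSG^\wedge_p]$ lies in $J(Y)$.

We first show that, modulo $J(Y)$, the class $\xi$ lifts to a class $\xi_c\in c_\otimes^1(Y)$. If $p=2$, then $\rho'\circ\xi$ is null by (iii), and the claim follows from Proposition \ref{two}.

Let $p$ be odd. Since $[\xi]$ is in the image of $\iota$, its trace $t(\xi)\in\Sp^0(Y\times B\T)$ is pulled back from $Y$. By Proposition \ref{trace}, this trace is $\pi_{1!}(\xi)$, and its restriction to $Y$ is $\eta\xi=0$ in $(gl_1\Sp)^0(Y)$. Hence $\pi_{1!}(\xi)=0$. We apply Lemma \ref{measure} to the image of $\xi$ under the map of spectra
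\[
gl_1\Sp\to gl_1L_{K(1)}\Sp\xrightarrow{\log}L_{K(1)}\Sp .
\]
By naturality of $\log$, the class $\Log(\xi)\in bso^1(Y)$ vanishes in $KU_p^1(Y)$. The map $KO_p^1(Y)\to KU_p^1(Y)$ is injective since $p$ is odd. The map $bso^1(Y)\to KO_p^1(Y)$ is injective since $KO_p^0(Y)\to H^0(Y;\Z_p)$ is surjective. Hence $\Log(\xi)=0$. By Theorem \ref{classical}, the image of $\xi$ in $(g/o)^1(Y)$ comes from $c_\otimes^1(Y)$, which proves the claim.

For every $p$, the image of $\xi_c$ in $[Y,BG]$ now lies in $\mathcal S$. Since $\Lambda$ factors through $\Omega^\infty\Wh$, we have $\Lambda(\xi_c)=0$ in $\Sp_p^1(Y)$. By Corollary \ref{inj}, we get $\Lambda'(\xi_c)=0$ in $c^1(Y)$. Theorem \ref{cokj} gives $\xi_c=0$, and so $\xi\in J(Y)$.
\end{proof}

\appendix
\section{The image of $J$}

This appendix collects the classical results used in Sections 3 and 4. Everything is completed at $p$.

Let $c$ be the $1$-connected cover of the fiber of $\Sp_p\to L_{K(1)}\Sp$. Let $c_\otimes$ be the $1$-connected cover of the fiber of $gl_1\Sp_p\to gl_1L_{K(1)}\Sp$. Translation by $1$ is an equivalence from the zero component $Q$ of $\Omega^\infty\Sp_p$ to $SG$, and it carries $\cok=\Omega^\infty c$ to $\cok_\otimes=\Omega^\infty c_\otimes$. By the description of $L_{K(1)}\Sp$ in \cite{Bou}, this is the classical space of that name.

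Let $bo_\otimes$ and $bso_\otimes$ be the $0$-connected and $1$-connected covers of $gl_1KO_p$. Real line bundles split off $bo_\otimes$, with complement $bso_\otimes$. Part (i) below is Sullivan's splitting, with the infinite loop structures of \cite[Chapters V and VIII]{May} and \cite{MST}; see also \cite[Chapter 5]{MaMi}. Part (ii) is due to Hodgkin and Snaith \cite{HS}.

\begin{theorem}\label{classical}
\leavevmode
\begin{enumerate}[(i)]
\item There is a fiber sequence of spectra $c_\otimes\to g/o\xrightarrow{e}bso_\otimes$. The first map is the composite $c_\otimes\to sg\to g/o$. The restriction of $e$ to $sg$ is the unit map $sg\to bo_\otimes$ followed by the projection. The underlying fibration of spaces splits, so that $G/O\simeq BSO_\otimes\times\cok_\otimes$.
\item The space $\cok$ is $K(1)$-acyclic. Hence so is the bar construction $B\cok_\otimes$.
\end{enumerate}
\end{theorem}

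\begin{corollary}\label{inj}
The map $\cok\to Q$ has a retraction, and $c^1(Y)\to\Sp_p^1(Y)$ is injective for every space $Y$.
\end{corollary}

\begin{proof}
The retraction is the composite $Q\simeq SG\to G/O\to\cok_\otimes\simeq\cok$. Let $j$ be the cofiber of $c\to\Sp_p$. The retraction and the projection give an equivalence from $Q$ to the product of $\cok$ and the zero component of $\Omega^\infty j$. So $\Omega^\infty\Sp_p\to\Omega^\infty j$ has a section, and $\Sp_p^0(Y)\to j^0(Y)$ is surjective.
\end{proof}

The Bousfield--Kuhn functor $\Phi$ takes pointed spaces to $K(1)$-local spectra, and it satisfies $\Phi\Omega^\infty E\simeq L_{K(1)}E$ naturally in $E$. The mod $p$ homotopy groups of $\Phi Y$ are the $v_1$-periodic homotopy groups of $Y$; see \cite{Ku}. For a $K(1)$-local $E_\infty$-ring $R$ it gives a natural map of spectra
\[
\log\colon gl_1R\to L_{K(1)}gl_1R\simeq R .
\]
By \cite[Theorem 1.9]{Re}, for $u\in KU_p^0(Y)^\times$ this map is given by
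\begin{equation}\label{rezk}
u\longmapsto\frac1p\log\frac{u^p}{\psi^p(u)} .
\end{equation}
The spectra $bso_\otimes$ and $bso$ are equivalent by \cite{AP}. Hence $\log$ identifies $bso_\otimes$ with the $1$-connected cover $bso$ of $KO_p$. We define
\[
\Log\colon sg\to g/o\xrightarrow{e}bso_\otimes\xrightarrow{\log}bso .
\]
It is null on $so$ and on $c_\otimes$. The summand of line bundles in $bo_\otimes$ is $K(1)$-acyclic. So the composite of $\Log$ with $bso\to KO_p$ is the unit map $sg\to gl_1KO_p$ followed by $\log$.

\end{document}
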